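# Quotients of the Boundary of a Hyperbolic Group and the Vanishing of ℓᵖ-Cohomology

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be a one-ended hyperbolic group and let $\sim$ be a closed, $G$-invariant equivalence relation on $\partial G$. We show that only finitely many orbits of classes contain a nondegenerate continuum. If all classes are connected, then $\partial G/\!\sim$ is a point or a Bowditch boundary of $G$. This determines the form of the $\ell^p$-equivalence relation.

It follows that $\ell^pH^1(G)=0$ for $p\le k$ whenever $H^j(G;\mathbb QG)=0$ for all $j\le k$. For a closed aspherical $n$-manifold with hyperbolic fundamental group this gives vanishing for $p\le n-1$, which is the best possible range.

## 1 Preliminaries

Subsection 1.1 describes the problem and the results, and Subsection 1.2 the plan of the proof. The last two subsections collect notation and standard facts.

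### 1.1 Introduction

**Functions of Finite Energy.** For a finitely generated group $G$ and a function $u:G\to\mathbb R$, write $du$ for the differences of $u$ along the edges of a Cayley graph. The first $\ell^p$-cohomology is
$$\ell^pH^1(G)=\{u\mid du\in\ell^p\}\,/\,(\ell^p(G)+\mathbb R).$$
For a non-elementary hyperbolic group it is nonzero when $p$ is large. The exponent at which it first appears is a quasi-isometry invariant, studied by Pansu [Pa1] and Gromov [Gr, §8]. For a closed real hyperbolic $n$-manifold it vanishes exactly when $p\le n-1$. Can it appear earlier for some other closed aspherical $n$-manifold with hyperbolic fundamental group?

**From Curvature to Topology.** Pansu's vanishing theorems [Pa1, Pa2] depend on the pinching of the curvature. Without a discrete cocompact group this cannot be avoided: in every dimension $n\ge3$ there are negatively curved homogeneous spaces whose exponent is arbitrarily close to $1$. Bourdon and Pajot [BP] identify the exponent with the conformal dimension when the boundary is a Loewner space, but Bourdon [Bo] showed that in general it may be smaller.

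For $p=2$ our question is the Singer conjecture in degree one. See [DO] for right-angled Coxeter groups and [OAI] for aspherical manifolds of dimension four.

**Objective.** The obstacle is the *$\ell^p$-equivalence relation* $\sim_p$ of [Gr, Bo, BK2]. Two boundary points are equivalent if no function with $du\in\ell^p$ that extends continuously to $\partial G$ separates them. For Coxeter groups, Bourdon and Kleiner [BK1] used reflections to show that the classes of any closed invariant relation with connected classes are points or limit sets of parabolic subgroups. In [BK2] they determined $\sim_p$ for certain amalgams. These are the closest earlier results. We obtain a description for every one-ended hyperbolic group.

**Theorem 7.1.** *Let $G$ be a one-ended hyperbolic group and $\sim$ a closed, $G$-invariant equivalence relation on $\partial G$ with connected classes and more than one class. Then there is a finite, possibly empty, almost malnormal family $\mathcal P$ of quasiconvex subgroups of infinite index such that the classes with more than one point are the translates of the limit sets of the $P\in\mathcal P$. The quotient is the Bowditch boundary $\partial(G,\mathcal P)$.*

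Connectedness is needed. The Cannon–Thurston map of a fibred hyperbolic 3-manifold exhibits the 2-sphere as an equivariant quotient of the boundary circle of the fibre group.

**Main Theorem.** This description answers the question above, with no assumption on curvature.

**Theorem 7.4.** *Let $G$ be a hyperbolic group and $k\ge1$ an integer with $H^j(G;\mathbb QG)=0$ for $0\le j\le k$. Then $\ell^pH^1(G)=0$ for $1\le p\le k$. In particular, if $G$ is the fundamental group of a closed aspherical manifold of dimension $n\ge2$, then $\ell^pH^1(G)=0$ for $1\le p\le n-1$.*

By [BM], the hypothesis says that $\partial G$ is nonempty and has no reduced rational Čech cohomology in degrees below $k$.

### 1.2 Structure of this Paper

**Section 2** attaches a convex hull to each class, and a centre to each pair of classes.

**Section 3** shows that a random path along a hull which is unpredictable in both time directions meets a fixed finite set of classes. The starting point is the principle of Rokhlin and Sinai [RS] that a quantity determined both by the past and by the future carries no entropy.

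**Section 4** turns this into a bound on hitting times. Invariant measures are obtained by averaging over scales, as in Furstenberg's work [Fu].

**Section 5** steers paths through successive scales of a continuum and proves the finiteness theorem.

**Section 6** produces a quotient of $\partial G$ of dimension less than $p$ from a nonzero class in $\ell^pH^1(G)$. It does not depend on Sections 2–5.

**Section 7** proves the two theorems.

### 1.3 Notation

**Group.** $G$ is a one-ended hyperbolic group with a fixed Cayley graph, word length $|g|$ and word distance $\operatorname{dist}$.

**Boundary.** We write $B=\partial G$. It carries a visual metric $d$, comparable to $e^{-\epsilon(\xi|\xi')}$. For each $\xi\in B$ we fix a geodesic ray $\gamma_\xi$ from $1$ to $\xi$.

**Entropy.** $H$ is Shannon entropy, $I$ is mutual information, and logarithms have base $2$. Besides the chain rule we use two facts.

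- **(E1)** Suppose an event concerning $(X,X')$ has probability at most $\theta<1$ under the product of the marginal laws. Then its true probability is at most $(I(X;X')+1)/\log(1/\theta)$. This is the data processing inequality.
- **(E2)** For a stationary process $(a_t)$ on a finite alphabet, the mutual information between $(a_1,\dots,a_n)$ and $(a_t)_{t\le0}$ is $H(a_1,\dots,a_n)-nh=o(n)$, where $h$ is the entropy rate. The same holds with $(a_t)_{t>n}$ in place of $(a_t)_{t\le0}$.

### 1.4 Hyperbolic Groups

A general reference is [BH]. There are constants $C_0,\kappa\ge1$ such that
$$d(\xi,\xi')\le2e^{-\epsilon t}\ \Longrightarrow\ \operatorname{dist}(\gamma_\xi(t),\gamma_{\xi'}(t))\le C_0,\tag{1}$$
$$\gamma_\xi(t)=\gamma_{\xi'}(t)\ \Longrightarrow\ d(\xi,\xi')<\kappa e^{-\epsilon t}.\tag{2}$$

A *centre* of a nonempty finite set $O\subset G$ is a vertex that minimises the maximal distance to the points of $O$. The centres of $O$ form a set of uniformly bounded diameter.

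The space $B$ is doubling, and each element of $G$ acts on it by a bi-Lipschitz map. It is connected and locally connected [BM, Sw], hence locally path connected. Since $G$ is nonamenable, $\|f\|_p\le C_p\|df\|_p$ for all finitely supported $f$.

## 2 Fibres and Their Hulls

In Sections 2–5 we fix a closed, $G$-invariant equivalence relation on $B$, with quotient map $q:B\to Z$. Then $Z$ is a compact metrisable $G$-space. Put $B_y=q^{-1}(y)$, and let $Z^*$ be the set of $y$ for which $B_y$ has more than one point. We assume $Z^*\neq\emptyset$.

### 2.1 Hulls

For $y\in Z^*$, the *hull* $Y_y$ is the union of all geodesics with both endpoints in $B_y$. Hulls are uniformly quasiconvex, $Y_{gy}=gY_y$, and $Y_y$ accumulates only at points of $B_y$. Hence bounded neighbourhoods of two different hulls have only finitely many vertices in common. For fixed $g$ and $D$, the set $\{y\mid\operatorname{dist}(g,Y_y)\le D\}$ is closed in $Z$, by the Arzelà–Ascoli theorem.

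For a finite set $E\subset Z^*$ define
$$\|y\|_E=\min\{|g|\mid g^{-1}y\in E\}\in[0,\infty].$$
The function $g\mapsto\|g^{-1}y\|_E$ is 1-Lipschitz. The sets $\{\|y\|_E\le c\}$ are finite and grow at most exponentially in $c$. Moreover
$$\operatorname{dist}(g,Y_y)\le\|g^{-1}y\|_E+\mathrm{const}(E).\tag{3}$$

**Lemma 2.1.** *For each finite $E\subset Z^*$ there is a number $D(E)$ such that, for all $y\ne y'$, the set $\{g\mid g^{-1}y\in E,\ g^{-1}y'\in E\}$ has diameter at most $D(E)$.*

**Proof of Lemma 2.1:** After a translation we may assume that the set contains $1$. This leaves finitely many pairs $(y,y')$. For each of them the set is finite by (3). ∎

### 2.2 Paths

Fix an integer $s>4C_0$, the *step*. A *path* is a finite or infinite sequence $(g_t)$ in $G$ with
$$\big|\operatorname{dist}(g_t,g_{t'})-s|t-t'|\big|\le2C_0 .$$
Each vertex of a path is uniformly close to any geodesic joining an earlier vertex to a later one. The increments $g_{t-1}^{-1}g_t$ lie in a finite alphabet $\mathcal A$.

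Let $\Omega\subset\mathcal A^{\mathbb Z}$ be the compact space of bi-infinite paths with $g_0=1$, and let $\sigma$ be the shift. Each $\omega\in\Omega$ has two distinct endpoints $\omega^\pm$. The set
$$\mathcal L=\{\omega\in\Omega\mid q(\omega^-)=q(\omega^+)\}$$
is closed and invariant. On $\mathcal L$ put $z_t=g_t^{-1}q(\omega^\pm)\in Z^*$. Thus $z_t$ is a function of the increments up to time $t$, and it is also a function of the increments after time $t$.

**Lemma 2.2.** *Let $\omega\in\Omega$ and $D\ge0$. If each finite part of $\omega$ lies in the $D$-neighbourhood of some hull, then $\omega\in\mathcal L$.*

**Proof of Lemma 2.2:** Let $Y_{y_n}$ serve for the times $[-n,n]$, and let $y$ be a limit point of the $y_n$. Then all of $\omega$ lies within $D$ of $Y_y$, so $\omega^\pm\in B_y$. ∎

**Lemma 2.3.** *There is a constant $C_1$ with the following property. For each $n$ and all distinct $y,y'\in Z^*$ there is a set $V_n(y,y')\subset G$ with at most $C_1$ elements, depending in a Borel way on $(y,y')$, such that every path $1=g_0,\dots,g_{2n}$ satisfies*
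$$g_n\in V_n(y,y')\qquad\text{or}\qquad g_{2n}^{-1}g_n\in V_n(g_{2n}^{-1}y,\,g_{2n}^{-1}y').$$

**Proof of Lemma 2.3:** The vertices minimising $\operatorname{dist}(\cdot,Y_y)+\operatorname{dist}(\cdot,Y_{y'})$ form a nonempty finite set. Its set of centres $c(y,y')$ is equivariant, Borel and uniformly bounded.

Let $c\in c(y,y')$. Since triangles are thin, $g_n$ lies within a uniform distance $D$ of $[1,c]$ or of $[g_{2n},c]$. So let $V_n(y,y')$ consist of those $g$ with $\big||g|-ns\big|\le2C_0$ which lie within $D$ of a geodesic from $1$ to a point of $c(y,y')$. ∎

## 3 Entropy of Paths in a Hull

By Lemma 2.3, knowing two different fibres almost determines the first half of a path as seen from its start, or the second half as seen from its end. We produce a second fibre that carries almost no information about the path. For an unpredictable path it must then often coincide with the first.

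**Definition 3.1.** A random pair $(y,w)$, with $y\in Z^*$ and $w$ a path $1=g_0,\dots,g_{2n}$, is *unpredictable* if

(a) $\mathbb P(g_n=g\mid y)\le2^{-n}$ for all $g\in G$, and

(b) $H(g_n^{-1}g_{2n}\mid g_{2n}^{-1}y)\ge n/2$.

**Proposition 3.1.** *There is a finite set $F\subset Z^*$ with the following property. For each invariant probability measure $\nu$ on $\mathcal L$ there are an integer $n$ and a neighbourhood $\mathcal V$ of the $\nu$-law of $(g_0,\dots,g_{2n})$ such that $\mathbb P(y\in F)>0$ for every unpredictable pair $(y,w)$ with the law of $w$ in $\mathcal V$.*

**Proof of Proposition 3.1:** It suffices to find $n$, an open $\mathcal V$ and a finite $F$ for a single $\nu$. The invariant measures form a compact set, so finitely many such choices cover it, and we take the union of the corresponding sets $F$.

Put $a=\log|\mathcal A|\ge1$ and $\eta=1/(24a)$. By (E2) we can choose $n$ such that, under $\nu$, both $I(w;z_0)$ and $I(w;z_{2n})$ are less than $\eta n$. We also require
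$$1+\log C_1\le\eta n,\qquad \frac{\eta n+1}{n-\log C_1}\le3\eta .$$

Let $\mu$ be the $\nu$-law of $z_0$, and let $\mu_w$ be its conditional law given $w$. If $\nu(w)=0$, put $\mu_w=\mu$. Given an unpredictable pair $(y,w)$, draw $\tilde y$ according to $\mu_w$, conditionally independently of $y$.

For a fixed channel with finitely many inputs, mutual information is continuous in the input law. So we can choose $\mathcal V$ so small that
$$I(w;\tilde y)\le\eta n,\qquad I(w;g_{2n}^{-1}\tilde y)\le\eta n,\tag{4}$$
and $\mathbb P(w)\le2\nu(w)$ whenever $\nu(w)>0$. The law of $\tilde y$ is then at most $3\mu$. By conditional independence, (4) remains true with $(y,w)$ in place of $w$.

Let $\mathcal E_1$ and $\mathcal E_2$ be the events that $y\ne\tilde y$ and that the first, respectively the second, alternative of Lemma 2.3 holds for $(y,\tilde y)$. If $\tilde y$ were independent of $(y,w)$, condition (a) would bound the probability of $\mathcal E_1$ by $C_12^{-n}$. Hence (E1) gives
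$$\mathbb P(\mathcal E_1)\le3\eta .$$

Next we estimate the entropy of the second half of the path. We use (b) and (4) for the lower bound, and condition on whether $\mathcal E_2$ occurs for the upper bound:
$$\frac n2-\eta n\le H\big(g_n^{-1}g_{2n}\mid g_{2n}^{-1}y,\ g_{2n}^{-1}\tilde y\big)\le1+\log C_1+(1-\mathbb P(\mathcal E_2))\,an .$$
Therefore $1-\mathbb P(\mathcal E_2)\ge1/(4a)=6\eta$. Since $\{y\ne\tilde y\}=\mathcal E_1\cup\mathcal E_2$, we obtain
$$\mathbb P(y=\tilde y)\ge3\eta .$$

Given $w$, the variables $y$ and $\tilde y$ are independent and $\mu_w\ll\mu$. So almost surely they can coincide only at an atom of $\mu$. Let $F$ be a finite set of atoms such that the remaining atoms have total $\mu$-mass less than $\eta$. Then $\tilde y$ is one of the remaining atoms with probability less than $3\eta$, and so $\mathbb P(y=\tilde y\in F)>0$. ∎

We fix such a set $F$ and write $\|y\|=\|y\|_F$. It depends on the step $s$.

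## 4 Branching Paths

In this section we assume unpredictability in the forward direction only. The backward condition (b) will follow from a bound at the end of the path, or from stationarity.

**Definition 4.1.** A random infinite path, adapted to a filtration $(\mathcal F_t)$, is *branching* if
$$\mathbb P(g_{t+n}=g\mid\mathcal F_t)\le2^{-n}\qquad\text{for all }t,n\ge0\text{ and }g\in G.$$
An invariant measure on $\mathcal L$ is branching if this holds when $\mathcal F_t$ is generated by all increments up to time $t$.

### 4.1 Hitting Times

Consider a branching path $(g_t)_{t\ge0}$ with non-random $g_0$, and a non-random $y\in Z^*$. Write $y_t=g_t^{-1}y$, and let $T$ be the first time at which $y_t\in F$.

**Proposition 4.1.** *For each finite $E\subset Z^*$ and each $c\ge0$ there is a number $N(E,c)\ge1$, independent of the path and of $y$, such that every bounded stopping time $\tau\le T$ with $\mathbb E\|y_\tau\|_E\le c$ satisfies $\mathbb E\tau\le N(E,c)$.*

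**Proof of Proposition 4.1:** Suppose there is a sequence of examples with $\mathbb E\tau\to\infty$. In each example, pick a path together with a time $t\ge0$ according to the probability measure
$$\hat{\mathbb P}=\frac{1}{\mathbb E\tau}\,\mathbf 1_{\{t<\tau\}}\cdot(\mathbb P\times\text{counting measure}).$$
A shift changes the law of the increments after time $t$ by at most $2/\mathbb E\tau$. So along a subsequence these laws converge to the one-sided law of an invariant measure $\nu$ on $\Omega$.

*Step 1: $\nu$ lives on $\mathcal L$.* Let $\beta$ and $\beta'$ be shortest geodesics to $Y_y$ from $g_0$ and from $g_\tau$. Every $g_t$ with $t\le\tau$ lies within a uniform distance $D$ of $\beta\cup Y_y\cup\beta'$.

For a given $t$, only boundedly many vertices near the non-random segment $\beta$ can equal $g_t$, and each does so with probability at most $2^{-t}$. The expected length of $\beta'$ is bounded by (3). Hence the expected number of times $t\le\tau$ with $\operatorname{dist}(g_t,Y_y)>D$ is bounded along the sequence. It follows that each finite word of positive $\nu$-measure describes a path within $D$ of some hull. Now Lemma 2.2 applies.

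*Step 2: entropy.* Let $\mu_j$ be the $\hat{\mathbb P}$-law of $y_{t+j}$. It has finite support, and
$$\mathbb E\tau\cdot\mu_j+\sum_{i<j}\operatorname{law}(y_i)=\mathbb E\tau\cdot\mu_0+\sum_{i<j}\operatorname{law}(y_{\tau+i}).$$
The sets $\{\|x\|_E\le l\}$ grow at most exponentially in $l$, so $H(y_\tau)$ is bounded in terms of $E$ and $c$. For fixed $j$, all the laws in the two sums therefore have bounded entropy.

Divide the identity by $\mathbb E\tau+j$. The entropy of a mixture differs from the weighted mean of the entropies by at most the entropy of the weights. We conclude that $H(\mu_j)-H(\mu_0)\to0$ for each fixed $j$.

*Step 3: the contradiction.* Take $n$ and $\mathcal V$ for $\nu$ from Proposition 3.1. Under $\hat{\mathbb P}$ consider the pair formed by $y_t$ and the path $(g_t^{-1}g_{t+i})_{0\le i\le2n}$. The law of this path eventually lies in $\mathcal V$.

Both $y_t$ and the event $\{t<\tau\}$ are $\mathcal F_t$-measurable, so (a) holds. For the same reason $h=g_{t+n}^{-1}g_{t+2n}$ satisfies $H(h\mid y_{t+n})\ge n$. The pairs $(h,y_{t+n})$ and $(h,y_{t+2n})$ determine each other. Hence
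$$H(h\mid y_{t+2n})=H(h\mid y_{t+n})+H(\mu_n)-H(\mu_{2n})\ge n-o(1),$$
so (b) eventually holds. Then $\hat{\mathbb P}(y_t\in F)>0$, which is impossible because $t<\tau\le T$. ∎

Put $R=2+(s+2C_0)N(F,2)$. Since $\|y_0\|\le\|y_\tau\|+(s+2C_0)\tau$, we get:

**Corollary 4.2.** *If some bounded stopping time $\tau\le T$ has $\mathbb E\|y_\tau\|\le2$, then $\|y_0\|\le R$.*

### 4.2 Invariant Measures

**Proposition 4.3.** *For every branching invariant probability measure $\nu$ on $\mathcal L$,*
$$\nu\big(\|z_t\|\le R\text{ for all }t\in\mathbb Z\big)>0 .$$

**Proof of Proposition 4.3:** We first show that $\nu(z_0\in F)>0$. The pair $(z_0,(g_0,\dots,g_{2n}))$ satisfies (a), because $z_0$ is determined by the past.

The numbers $b_n=H(g_n\mid z_n)$ are subadditive, because $g_n^{-1}g_{n+n'}$ and $z_{n+n'}$ determine $z_n$. By (E2),
$$b_n=H(g_n)-I(g_n;z_n)\ge n-o(n).$$
Hence $b_n\ge n$ for every $n$. This gives (b), and Proposition 3.1 applies.

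By Poincaré recurrence, the invariant set $\mathcal L'$ of paths for which $z_t\in F$ infinitely often in both time directions has positive measure. On $\mathcal L'$ all $z_t$ lie in the countable set $GF$. It therefore suffices to show that $\|x\|\le R$ whenever $x\notin F$ and $\nu(\mathcal L'\cap\{z_0=x\})>0$.

Let $\mathcal E$ be the event that $z_0=x$ and that the most recent visit to $F\cup\{x\}$ before time $0$ exists and is a visit to $F$. It has positive measure and is determined by the past. Conditioned on $\mathcal E$, the future is thus a branching path, and we take $y=x$.

The sets $\sigma^t(\mathcal E\cap\{T>t\})$, $t\ge0$, are pairwise disjoint, so $\mathbb E(T\mid\mathcal E)<\infty$. For $\tau=\min(T,l)$ it follows that
$$\mathbb E(\|y_\tau\|\mid\mathcal E)\le\nu(T>l\mid\mathcal E)\,\big(\|x\|+(s+2C_0)l\big)\longrightarrow0\qquad(l\to\infty).$$
Corollary 4.2 gives $\|x\|\le R$. ∎

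## 5 Continua in a Fibre

This section is devoted to the finiteness theorem.

**Theorem 5.5.** *For each $\delta>0$, only finitely many fibres of $q$ contain a continuum of diameter at least $\delta$.*

### 5.1 Idea

Repeated bisection of a curve yields branching paths whose step $M$ does not depend on the curve. This gives a first finite set $F$. We call a piece of the curve good if, for a while, all its rays see one fibre near $F$.

A bad piece contains two bad pieces at a much smaller scale. So we can steer a branching path of a longer step $mM$ without getting trapped in good pieces. Proposition 4.3 then supplies a bad piece which is close to a single fibre, but with poor constants. Bisecting once more with step $M$ improves these constants so much that the piece turns out to be good.

### 5.2 Choice of Constants

1. Fix an integer $M>4C_0$ with $\lambda:=e^{-\epsilon M}\le1/(100\kappa)$. From now on $F$, $\|\cdot\|$, $T$, $N$ and $R$ refer to the step $s=M$.
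2. Put $R_1=R+M+C_0$ and $E_1=\{x\mid\|x\|\le R_1\}$. Fix an integer $L\ge R_1N(F,R_1)$ with $(L-1)M>D(E_1)$.
3. Put $m=3L+1$. Proposition 4.3, applied with the step $mM$, gives a finite set $F^*\subset Z^*$. Under each branching invariant measure of that step, with positive probability $z_t\in F^*$ for all $t$.
4. Fix an integer $r\ge2$ with $(r-1)mM-2C_0>D(E_1\cup F^*)$.
5. Put $E_2=E_1\cup\{x\mid\|x\|_{F^*}\le mM+C_0\}$. Let $R_2\ge2$ bound all finite values of $\|\cdot\|$ on $E_2$.
6. Fix an integer $t_0\ge R_2N(E_2,0)$ and put $b=2r+t_0$.

Write $g(\xi,k)=\gamma_\xi(kM)$. We say that $\xi$ is *$c$-near $y$ at level $k$* if $\|g(\xi,k)^{-1}y\|\le c$. By the choice of $L$:

$(*)$ If $\xi$ is $R_1$-near both $y$ and $y'$ at two levels which differ by at least $L-1$, then $y=y'$.

### 5.3 Good and Bad Pieces

Let $\alpha:[0,1]\to B$ be continuous. When we speak of the points, the diameter or the distance of closed subintervals, we mean those of their images under $\alpha$.

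A *piece of level $k$* is a closed subinterval with diameter in $[\lambda^k,2\lambda^k]$. It is *small* if its diameter is $\lambda^k$. Two pieces of level $k$ are *far apart* if their distance is at least $4\kappa\lambda^k$.

An interval of diameter at least $\lambda^k$ is a finite union of small pieces of level $k$. Any two small pieces of level $k$ in it are therefore joined by a finite sequence of such pieces in which neighbours intersect. For each $k'>k$ it also contains two small pieces of level $k'$ which are far apart.

The *vertex* of a piece $X$ of level $k$ is $v(X)=g(\xi,k)$, where $\xi$ is the initial point of $X$. By (1), the vertices of nested pieces at equally spaced levels form a path.

A *bisection path* starts at $g(\xi,k)$, where $\xi$ is any point of a small piece of level $k$. At each step it takes two far apart small pieces of the next level inside the current piece, selects one by a fair coin, and moves to its vertex. By (2), different sequences of tosses lead to different vertices. So it is a branching path of step $M$.

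**Lemma 5.1.** *Let $J$ be an interval of diameter at least $\lambda^k$ whose points are all $R_1$-near $y$ at the levels $k,\dots,k+L$. Then every bisection path started in $J$ at level $k$ has $\mathbb P(T>L)\le1/R_1$, and all points of $J$ are $R$-near $y$ at level $k$.*

**Proof of Lemma 5.1:** For $\tau=\min(T,L)$, Proposition 4.1 gives $\mathbb E\tau\le N(F,R_1)$. Hence $\mathbb P(T>L)\le1/R_1$ and $\mathbb E\|y_\tau\|\le1$. Now apply Corollary 4.2. ∎

**Definition 5.1.** A piece of level $k$ is *$y$-good* if all its points are $R$-near $y$ at the levels $k,\dots,k+L$. It is *bad* if there is no such $y$. Its *children* are the pieces of level $k+m$ which it contains.

By $(*)$, a good piece determines $y$. Intersecting good pieces whose levels differ by at most one have the same $y$.

**Lemma 5.2.** *Suppose no two bad small children of a piece $X$ are far apart. Then $X$ is $y$-good for some $y$, and it has two $y$-good small children which are far apart.*

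**Proof of Lemma 5.2:** Let $k$ be the level of $X$. All bad small children lie in the open ball $U$ of radius $\varrho=7\kappa\lambda^{k+m}$ about some point $\xi_0$ of $X$. Note that $2\varrho\le\lambda^{k+m-1}$. Every component of $X\setminus\alpha^{-1}(U)$ has an endpoint at distance $\varrho$ from $\xi_0$.

Let $J$ be a component of diameter at least $\lambda^j$, where $j\le k+m$. Its small pieces of level $k+m$ are good, with a common value $y_J$. We claim:
$$\text{all points of }J\text{ are }R\text{-near }y_J\text{ at the levels }j,\dots,k+m+L.\tag{5}$$
This is clear from level $k+m$ on. If it holds from level $i+1$ on, where $j\le i<k+m$, then all points are $(R+M)$-near $y_J$ at level $i$. Lemma 5.1 improves this to $R$, and (5) follows by downward induction.

Some component $J_0$ has diameter at least $\lambda^k/2-\varrho\ge\lambda^{k+1}$. Put $y=y_{J_0}$. Then $J_0$ contains the two children we want. Let $\eta_0$ be an endpoint of $J_0$ at distance $\varrho$ from $\xi_0$.

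Take a point $\xi$ of $X$ and a level $i$ with $k+1\le i\le k+2L$. There are two cases.

- If $d(\xi,\eta_0)\le2\lambda^i$, then $\xi$ is $(R+C_0)$-near $y$ at level $i$, by (1) and (5).
- Otherwise $\xi$ lies in a component $J$ of diameter at least $2\lambda^i-2\varrho\ge\lambda^i$. One endpoint of $J$ is within $\lambda^{k+m-1}$ of $\eta_0$. By (1) and (5), $\eta_0$ is $(R+C_0)$-near both $y$ and $y_J$ at the levels $i$ and $i+L\le k+m-1$. So $y_J=y$ by $(*)$, and $\xi$ is $R$-near $y$ at level $i$.

Thus all points of $X$ are $R_1$-near $y$ at the levels $k,\dots,k+2L$. Applying Lemma 5.1 at each of the levels $k,\dots,k+L$ shows that $X$ is $y$-good. ∎

**Definition 5.2.** The pieces of *rank* $0$ are the bad pieces. For $j\ge1$, a piece has rank at most $j$ if it has two far apart small children of rank at most $j-1$. A piece is *allowed* if its rank is at most $r$. An *allowed chain* is a sequence of allowed pieces, each a child of the one before. Its *length* is its number of steps.

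By Lemma 5.2, a bad piece has two far apart bad small children. So the conditions "rank at most $j$" become weaker as $j$ grows, and every allowed piece has two far apart allowed small children. Enlarging a piece within its level does not increase its rank.

### 5.4 Construction of a Path

Let $K\subset B_z$ be a nondegenerate continuum. Fix two points of $K$ which realise its diameter. As $B$ is locally path connected, they are joined by curves $\alpha_i$ lying in the $1/i$-neighbourhood of $K$.

**Lemma 5.3.** *Suppose infinitely many $\alpha_i$ have a bad piece of one fixed level. Then there are an allowed piece $X$ of some $\alpha_i$ and a point $y\in Z^*$ such that $v(X')^{-1}y\in F^*$ for every piece $X'$ of every allowed chain of length at most $b$ starting at $X$.*

**Proof of Lemma 5.3:** Assume the contrary. Since allowed chains can always be prolonged, for each allowed $X$ and each $y$ some chain of length exactly $b$ violates the conclusion.

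We construct a random allowed chain starting at a bad piece of $\alpha_i$ of the given level. Divide time into blocks of $b$ steps. At the start of a block, list the vertex sequences of all allowed chains of length $b$ from the current piece. There are at most $|\mathcal A|^b$ of them, where $\mathcal A$ is the alphabet for the step $mM$. Choose one uniformly at random, and take a chain realising it as the *target*.

At each step toss a fair coin between two allowed children, chosen as follows.

- While we are on the target, one of them is the next target piece, of level $k'$ say. The other is an allowed child at distance at least $\kappa\lambda^{k'}$ from it. One of any two far apart allowed children has this property.
- Once we have left the target, use two far apart allowed children for the rest of the block.

Conditionally on the randomness used to choose the targets, different sequences of tosses give different vertices, by (2). So the vertices form a branching path of step $mM$.

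In each block, each listed sequence is followed with conditional probability at least $\theta=(2|\mathcal A|)^{-b}$. Call a stretch of the path *confined* if there is a $y$ with $g_t^{-1}y\in F^*$ throughout the stretch. Its first vertex leaves at most $|F^*|$ candidates for $y$. By our assumption, $j$ given consecutive blocks are confined with probability at most $|F^*|(1-\theta)^j$.

Average the law of the shifted increments over the first $n_i$ times. Let $n_i\to\infty$ so slowly that $1/i\le\lambda^{k'}$ for all levels $k'$ reached in that time. A subsequence converges to an invariant measure $\nu$ on $\Omega$. It is branching, because this condition consists of non-strict linear inequalities between measures of cylinders.

By (1), the vertices in question are uniformly close to rays ending in $K$. Apart from boundedly many initial ones they are therefore uniformly close to $Y_z$. So $\nu$ lives on $\mathcal L$ by Lemma 2.2. Under $\nu$, a stretch of $(j+1)b$ steps is confined with probability at most $|F^*|(1-\theta)^j$. Letting $j\to\infty$ contradicts the choice of $F^*$. ∎

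### 5.5 There Are No Bad Pieces

**Proposition 5.4.** *For each level, only finitely many $\alpha_i$ have a bad piece of that level.*

**Proof of Proposition 5.4:** Suppose not, and take $X$ and $y$ from Lemma 5.3. An allowed chain of length at most $r$ leads from $X$ to a bad piece $X_0$, of level $k_0$ say. Every piece $X'$ of every allowed chain of length at most $r+t_0$ from $X_0$ then satisfies
$$v(X')^{-1}y\in F^*.\tag{6}$$

*Step 1: if an allowed chain of length at most $t_0$ leads from $X_0$ to $X'$, then every small child $Q$ of $X'$ which is not allowed is $y$-good.*

Since $Q$ is not bad, it is $y'$-good for some $y'$. Put $D_{-1}=X'$. For $i=0,\dots,r-1$ we construct an allowed child $D_i$ of $D_{i-1}$, together with a small $y'$-good piece $Q_i\subset D_i$ of the same level and of rank greater than $r-i$.

First, $D_{i-1}$ has a small $y'$-good child $Q'$ of rank greater than $r-i$. For $i=0$ take $Q'=Q$. For $i\ge1$ the piece $Q_{i-1}$ has rank greater than $r-i+1>1$. By Lemma 5.2 it has two far apart $y'$-good small children, and they cannot both have rank at most $r-i$.

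If $Q'$ is allowed, put $D_i=Q_i=Q'$. Otherwise join $Q'$ to an allowed small child of $D_{i-1}$ by a sequence of small children in which neighbours intersect. Let $Q''$ be the first allowed member, let $Q_i$ be its predecessor, and put $D_i=Q_i\cup Q''$. All members before $Q''$ are good, so $Q_i$ is $y'$-good. Its rank exceeds $r$. The piece $D_i$ is allowed because it contains $Q''$. This completes the construction.

By (6) we have $v(D_i)^{-1}y\in F^*$, and by (1) we have $v(D_i)^{-1}y'\in E_1$. The distance from $v(D_0)$ to $v(D_{r-1})$ exceeds $D(E_1\cup F^*)$. So $y'=y$ by Lemma 2.1.

*Step 2: $X_0$ is $y$-good.*

Take a point $\xi$ of $X_0$ and a level $j$ with $k_0\le j\le k_0+L$. Run a bisection path inside $X_0$ from $g(\xi,j)$. Let $\rho$ be the first time at which its level is one of $k_0+m,\ k_0+2m,\dots$ and its current piece is not allowed. Put
$$\tau=\min(T,\ \rho+L,\ t_0).$$

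Consider times $t\le t_0$. If $t<\rho$, then $g_t$ is within $mM+C_0$ of a vertex satisfying (6). If $\rho\le t\le\rho+L$, then $\|y_t\|\le R$ by Step 1. So $y_\tau\in E_2$, and Proposition 4.1 gives
$$\mathbb P(\tau=t_0)\le N(E_2,0)/t_0\le1/R_2\le1/2 .$$
In particular $\|y_\tau\|$ is finite with positive probability. Hence $y\in GF$, and $\|y_\tau\|\le R_2$ always.

If $\tau=T$, then $\|y_\tau\|=0$. The remaining case is $\tau=\rho+L<\min(T,t_0)$. There $\|y_\tau\|\le R$. This case has probability at most $1/R_1$, by Lemma 5.1 applied to the $y$-good piece reached at time $\rho$. Altogether
$$\mathbb E\|y_\tau\|\le R_2\cdot\frac1{R_2}+R\cdot\frac1{R_1}\le2 .$$
By Corollary 4.2, $\xi$ is $R$-near $y$ at level $j$. Since $\xi$ and $j$ were arbitrary, $X_0$ is $y$-good. But $X_0$ is bad. ∎

**Theorem 5.5.** *For each $\delta>0$, only finitely many fibres of $q$ contain a continuum of diameter at least $\delta$.*

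**Proof of Theorem 5.5:** Choose $k$ with $\lambda^k\le\delta$. Let $K\subset B_z$ be a continuum of diameter at least $\delta$, and let $\xi\in K$ be the common initial point of the curves $\alpha_i$.

Given $l$, Proposition 5.4 provides an $i$ such that all pieces of $\alpha_i$ of the levels $k,\dots,k+l$ are good. Those which start at the parameter $0$ have a common value $y$. So $\xi$ is $R$-near $y$ at all these levels, and $\|y\|\le R+kM$.

Only finitely many $y$ satisfy this bound, so one of them works for all $l$. By (3), the ray $\gamma_\xi$ then stays at bounded distance from $Y_y$. Hence $\xi\in B_y$ and $z=y$. Thus $z$ lies in the finite set $\{\|x\|\le R+kM\}$. ∎

## 6 Functions of Finite Energy

A function with $du\in\ell^p$ need not extend continuously to $B$. We first find shells on which it varies little. Truncation along these shells, a standard device in potential theory, then yields a continuous function and a quotient of small dimension.

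**Proposition 6.2.** *Let $k$ be an integer, $1\le p\le k$, and suppose $\ell^pH^1(G)\ne0$. Then $B$ has a closed, $G$-invariant equivalence relation with connected classes whose quotient has more than one point and topological dimension at most $k-1$.*

### 6.1 Shells

For each vertex $g$ choose $\xi_g\in B$ such that $\gamma_{\xi_g}(|g|)$ is uniformly close to $g$. There is a constant $a\ge2$ with the following two properties.

- If $g$ and $h$ are adjacent, or if $h$ lies on a geodesic $[1,g]$, then $d(\xi_g,\xi_h)\le ae^{-\epsilon|h|}$.
- If $h$ lies on $\gamma_\xi$, then $d(\xi,\xi_h)\le ae^{-\epsilon|h|}$.

For $\zeta\in B$, an integer $n\ge1$ and a radius $t\in[e^{-\epsilon n},2e^{-\epsilon n}]$ put
$$U=\{g\mid |g|\ge n,\ d(\zeta,\xi_g)<t\},\qquad S_a=\{g\mid |g|\ge n,\ |d(\zeta,\xi_g)-t|\le ae^{-\epsilon|g|}\}.$$
Let $\partial U$ be the set of vertices of $U$ with a neighbour outside $U$. Then $\partial U\subset S_a$. If $g\in S_a$, then the vertices of $[1,g]$ of length at least $n$ lie in $S_{2a}$. The vertices of $S_{2a}$ of length $n$ lie within a uniform distance $C\ge1$ of $\gamma_\zeta(n)$.

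Given $u$ with $du\in\ell^p$, let $\phi(h)$ be the sum of $|du|$ over the edges in the $C$-ball about $h$. Then $\phi\in\ell^p(G)$. Put
$$\eta(\zeta,n)^p=\sum\big\{\phi(h)^p\ \big|\ |h|\ge n,\ d(\zeta,\xi_h)\le3ae^{-\epsilon n}\big\}.$$
This tends to $0$ as $n\to\infty$, uniformly in $\zeta$.

**Lemma 6.1.** *For all $\zeta$ and $n$, the radius $t$ can be chosen so that every function $f$ with $|df|\le|du|$ oscillates by at most $C'\eta(\zeta,n)$ on $S_a$. The constant $C'$ depends only on $G$ and $p$.*

**Proof of Lemma 6.1:** Let $m_j$ be the maximum of $\phi$ over the vertices of $S_{2a}$ of length $j$, or $0$ if there are none. Join each vertex of $S_a$ to $\gamma_\zeta(n)$, first along a geodesic towards $1$ and then by a path of length at most $C$. This shows that the oscillation is at most $2\sum_{j\ge n}m_j$.

Choose $t$ uniformly at random. A vertex $h$ of length $j$ lies in $S_{2a}$ with probability at most $4ae^{-\epsilon(j-n)}$, and only if it occurs in the sum defining $\eta(\zeta,n)$. Hence
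$$\mathbb E\,m_j\le(\mathbb E\,m_j^p)^{1/p}\le(4ae^{-\epsilon(j-n)})^{1/p}\,\eta(\zeta,n).$$
Now sum over $j$. ∎

We write $U(\zeta,n)$ for the set $U$ with such a radius.

### 6.2 A Quotient of Small Dimension

**Proof of Proposition 6.2:** Let $u$ represent a nonzero class.

*Step 1: two different values at infinity.* The function $u$ has no limit in $[-\infty,\infty]$ as $|g|\to\infty$. Indeed, if it had a finite limit $c$, then the inequality $\|f\|_p\le C_p\|df\|_p$ applied to $(|u-c|-\delta)^+$, with $\delta\to0$, would give $u-c\in\ell^p$. If the limit were $\pm\infty$, it would bound the norms of $(c\mp u)^+$ independently of $c$.

After truncating and rescaling we may therefore assume that $0\le u\le1$ and that both extreme values are taken infinitely often.

Take $g$ with $u(g)=0$ and $n=|g|$ large, and apply Lemma 6.1 with $\zeta=\xi_g$. Then $g\in S_a$. Since $B$ is connected, there is a point $\zeta_0$ with $d(\zeta,\zeta_0)=t$. The tail of $\gamma_{\zeta_0}$ lies in $S_a$, so $u\le1/10$ on it. In the same way $u\ge9/10$ on the tail of some $\gamma_{\zeta_1}$, and $\zeta_0\neq\zeta_1$.

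For large $n'$ the sets $U_i=U(\zeta_i,n')$ are disjoint, with $u\le1/5$ on $\partial U_0$ and $u\ge4/5$ on $\partial U_1$. Let $u'$ equal $1/5$ on $U_0$, equal $4/5$ on $U_1$, and elsewhere be the truncation of $u$ to $[1/5,4/5]$. Then $|du'|\le|du|$.

Let $W_i$ be the connected component of $U_i$ which contains the tail of $\gamma_{\zeta_i}$. It contains every vertex $g$ sufficiently close to $\zeta_i$. To see this, follow $[1,g]$ back to a fixed length much larger than $n'$, and cross to $\gamma_{\zeta_i}$ by a path of bounded length.

*Step 2: continuity.* Consider the functions $f:G\to[0,1]$ with $|df|\le|du|$ and $f=u'$ on $W_0\cup W_1$. They form a compact set for pointwise convergence. Choose one which minimises $\|df\|_p$.

Let $n$ exceed the distances from $1$ to $W_0$ and $W_1$, and let $U=U(\zeta,n)$. If $W_i$ meets $U$, it also meets $\partial U$. So truncating $f$ on $U$ to the smallest closed interval containing $f(\partial U)$ gives another competitor. The truncation does not increase $|df|$ on any edge. If it changed $f$, it would decrease $|df|$ on an edge leaving the set where $f$ is changed. By minimality it changes nothing.

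Thus $f$ oscillates by at most $C'\eta(\zeta,n)$ on $U$. So $f$ extends continuously to $B$, with $f(\zeta_0)\ne f(\zeta_1)$. The extension oscillates by at most $C'\eta(\zeta,n)$ on the open ball of radius $e^{-\epsilon n}$ about $\zeta$.

*Step 3: dimension.* For a finite set $A\subset G$ consider the map
$$\Phi_A:B\to\mathbb R^A,\qquad \xi\mapsto(f(g\xi))_{g\in A}.$$
Cover $B$ by the $\delta$-balls $O_\zeta$ about the points $\zeta$ of a maximal $\delta$-separated set. The elements of $A$ are bi-Lipschitz. So there is an $n$, with $e^{-\epsilon n}$ comparable to $\delta$, such that each $gO_\zeta$ lies in the open ball of radius $e^{-\epsilon n}$ about $g\zeta$.

Since $B$ is doubling, each vertex occurs in boundedly many of the sums $\eta(g\zeta,n)^p$, independently of $\delta$. Therefore
$$\sum_\zeta(\operatorname{diam}\Phi_A(O_\zeta))^p\le\mathrm{const}(A)\sum_{|h|\ge n}\phi(h)^p\longrightarrow0\qquad(\delta\to0).$$
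So $\Phi_A(B)$ has zero $k$-dimensional Hausdorff measure. By Szpilrajn's theorem [HW, Ch. VII] its topological dimension is at most $k-1$. The same bound holds for the inverse limit $\Phi_G(B)\subset\mathbb R^G$ [En].

The map $\Phi_G$ is not constant, and $G$ permutes its fibres. Let $B\to Z\to\Phi_G(B)$ be its monotone-light factorisation, so that the points of $Z$ are the components of these fibres. A light map between compact metric spaces does not lower dimension [HW, Ch. VI]. Hence $\dim Z\le k-1$. ∎

## 7 From Quotients to Cohomology

We now identify the quotients with connected fibres and bound their dimension from below. Comparison with Proposition 6.2 then gives the vanishing theorem.

**Theorem 7.1.** *Let $G$ be a one-ended hyperbolic group and $\sim$ a closed, $G$-invariant equivalence relation on $\partial G$ with connected classes and more than one class. Then there is a finite, possibly empty, almost malnormal family $\mathcal P$ of quasiconvex subgroups of infinite index such that the classes with more than one point are the translates of the limit sets of the $P\in\mathcal P$. The quotient is the Bowditch boundary $\partial(G,\mathcal P)$.*

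**Proof of Theorem 7.1:** We may assume $Z^*\ne\emptyset$. If $g$ is a vertex of $Y_y$, then the continuum $g^{-1}B_y$ contains the endpoints of a geodesic through $1$. So its diameter is bounded below by a positive constant. By Theorem 5.5, $g^{-1}y$ lies in a finite set independent of $g$ and $y$.

Hence $Z^*$ consists of finitely many orbits, and the stabiliser of each $y\in Z^*$ acts cocompactly on $Y_y$. This stabiliser is therefore quasiconvex, with limit set $B_y$. It has infinite index because $B_y\ne B$. Stabilisers of different points of $Z^*$ have disjoint limit sets, so they have finite intersection. Let $\mathcal P$ contain one stabiliser from each orbit.

A hyperbolic group is hyperbolic relative to any finite almost malnormal family of quasiconvex subgroups [Bow, Theorem 7.11]. The Bowditch boundary is obtained from $\partial G$ by collapsing each translate of their limit sets to a point [Tr]. ∎

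The relation $\sim_p$ is closed and invariant, and its classes are connected ([BK1, Proposition 10.1], see also [BK2, §3]). So we obtain:

**Corollary 7.2.** *For every one-ended hyperbolic group and every $p>1$, each class of $\sim_p$ is a point or the limit set of a quasiconvex subgroup. The classes of the second kind form finitely many orbits.*

**Proposition 7.3.** *In the situation of Theorem 7.1, let $k\ge1$ and suppose $H^j(G;\mathbb QG)=0$ for $j\le k$. Then the quotient $Z$ has dimension at least $k$.*

**Proof of Proposition 7.3:** Assume $\dim Z\le k-1$. Hyperbolic groups are of type FP over $\mathbb Q$. Recall also that the projective dimension of a nonzero $\mathbb QG$-module $V$ of type FP is the largest $j$ with $\operatorname{Ext}^j(V,\mathbb QG)\ne0$; compare [Br, VIII.6].

If $\mathcal P$ is empty, then $Z=B$. By [BM], $H^{j+1}(G;\mathbb QG)$ is the reduced Čech cohomology $\check H^j(B;\mathbb Q)$, which vanishes for $j\ge k$. So $H^*(G;\mathbb QG)$ vanishes in all degrees, which is impossible.

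Otherwise consider the exact sequence
$$0\longrightarrow V\longrightarrow\bigoplus_{P\in\mathcal P}\mathbb Q[G/P]\longrightarrow\mathbb Q\longrightarrow0 .\tag{7}$$
The groups $P$ are hyperbolic, so all three modules are of type FP. For a relatively hyperbolic pair of type $F_\infty$, Manning and Wang [MW] prove that
$$\operatorname{Ext}^j(V,\mathbb QG)=H^{j+1}(G,\mathcal P;\mathbb QG)\cong\check H^j(\partial(G,\mathcal P);\mathbb Q),$$
again with reduced cohomology. This vanishes for $j\ge k$. Hence there is a resolution
$$0\to V_{k-1}\to\dots\to V_0\to V\to0$$
by finitely generated projective modules.

By hypothesis $H^j(G;V_i)=0$ for $j\le k$. Dimension shifting therefore embeds $H^1(G;V)$ in $H^k(G;V_{k-1})=0$. So the middle module of (7) has a nonzero $G$-invariant vector. This is impossible, since every $P$ has infinite index. ∎

**Theorem 7.4.** *Let $G$ be a hyperbolic group and $k\ge1$ an integer with $H^j(G;\mathbb QG)=0$ for $0\le j\le k$. Then $\ell^pH^1(G)=0$ for $1\le p\le k$. In particular, if $G$ is the fundamental group of a closed aspherical manifold of dimension $n\ge2$, then $\ell^pH^1(G)=0$ for $1\le p\le n-1$.*

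**Proof of Theorem 7.4:** The hypothesis in degrees $0$ and $1$ says that $G$ is one-ended. If $\ell^pH^1(G)\ne0$, then Proposition 6.2 gives a quotient which contradicts Proposition 7.3.

For a closed aspherical $n$-manifold, $H^j(G;\mathbb QG)$ is the compactly supported cohomology of the universal covering. By Poincaré duality it vanishes for $j\ne n$, so we may take $k=n-1$. ∎

**Remark 7.1.** Cocompact lattices in real hyperbolic $(k+1)$-space satisfy the hypothesis and have $\ell^pH^1\ne0$ for every $p>k$ [Pa1]. So the range of exponents is optimal for each $k$.
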